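\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Oo}{O}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}
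\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{center}
\begin{Large}
Atomistic von-K\'arm\'an plate theory up to the fracture threshold
\end{Large}
\\[0.5cm]
Claude. Autonomous unpublished manuscript
\\[1cm]
\end{center}

\begin{abstract}
We determine when \emph{von-K\'arm\'an plate theory} is the $\Gamma$-limit of three-dimensional atomistic models whose interactions do not grow at infinity. For interatomic distance $\eps$ and thickness $h$, this was known if $h^5\ll\eps^3$. We prove that the sharp condition is $h^4\ll\eps$. For $h^4\gg\eps$ the limit vanishes, and for $h^4\sim\eps$ we derive a \emph{Griffith--von-K\'arm\'an theory} with cracks and folds from Lennard-Jones-type models. The main tool is a geometric rigidity estimate for deformations with a small jump set, which we prove in every dimension.
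\end{abstract}

\section{Introduction}

The purpose of this work is to find the exact range of thicknesses $h$ for which von-K\'arm\'an plate theory follows from atomistic models with breakable bonds and interatomic distance $\eps$, and to identify the theory that takes over at the end of this range.

In continuum elasticity, the plate theories of Kirchhoff and von K\'arm\'an were obtained as $\Gamma$-limits by Friesecke, James and M\"uller \cite{FJM02,FJM06}. Atomistic derivations are due to Schmidt \cite{Sch06} for Kirchhoff plates and to Braun and Schmidt \cite{BS} for von-K\'arm\'an plates; see \cite{BuS} for dynamics. The main theorem of \cite{BS} requires the energy of a lattice cell to grow quadratically, which excludes Lennard-Jones potentials. A second version in that paper needs no growth if $h^5/\eps^3\to0$, that is, for $\nu\ll\eps^{-2/5}$ atomic layers. We know of no result of this kind for thicker plates. The number $h^5/\eps^3$ is the total energy of a von-K\'arm\'an deformation in units of the bond energy, so under this condition not a single bond can break.

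Our first result, Theorem~\ref{thm:main}, replaces this condition by the optimal one. A crack across the plate breaks about $h/\eps^2$ bonds, and the ratio of this number to $h^5/\eps^3$ is $\eps/h^4$. We prove compactness and $\Gamma$-convergence to the von-K\'arm\'an functional whenever
\[ \eps/h^4\to\infty,\qquad\text{that is,}\qquad \nu\ll\eps^{-3/4}. \]
In this range a diverging number of bonds may break, in an arbitrary pattern. For potentials that are bounded at infinity, both assertions fail if $\eps/h^4$ stays bounded.

Our second result, Theorem~\ref{thm:critical}, concerns the threshold $\eps\sim h^4$. For pair potentials with an orientation penalty we compute the full $\Gamma$-limit. It is the von-K\'arm\'an energy plus an explicit anisotropic length of the cracks and folds. Related limits are known for linearly elastic brittle plates \cite{BH,AT}, nonlinear planar beams \cite{Sch17}, and atomistic rods with a fixed number of atoms in the cross section \cite{SZ}. Nonlinear plates with voids have been treated under a geometric restriction on the voids \cite{SaS} or with a curvature penalization \cite{FKZ2}.

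Both \cite{SZ} and \cite{FKZ2} point to the lack of quantitative rigidity estimates for cracked three-dimensional bodies. Piecewise rigidity is known qualitatively \cite{CGP}, and quantitatively in the plane \cite{FS} or in the presence of regularizing terms \cite{Fri,FKZ1}. In the linear theory, Korn inequalities for small jump sets hold in all dimensions by work of Chambolle, Conti and Francfort \cite{CCF} and of Cagnetti, Chambolle and Scardia \cite{CCS}; see \cite{Har} for thin domains. Our third result, Theorem~\ref{thm:rigidity}, is the nonlinear counterpart of \cite{CCS}. It states that the estimate of \cite{FJM02} holds in $SBV$ outside a set whose perimeter is controlled by the area of the jump set.

Its proof starts from the classical averaging device in the rigidity theory of surfaces and frameworks: the difference of two isometric configurations is an infinitesimal isometry of their mean. We push the displacement $y-\id$ forward under the map $\frac12(\id+y)$, counting preimages with signs. This needs no invertibility and produces no quadratic error, so that the linear argument of \cite{CCF} applies. At the threshold we also need a piecewise rigidity estimate, Lemma~\ref{lem:piecewise}. We do not claim that its exponent $5/7$ is optimal; any exponent above $2/3$ would do.

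Section~\ref{sec:results} describes the model and states the $\Gamma$-limits. Section~\ref{sec:prep} contains the rigidity estimates and applies them to lattice deformations. Compactness, lower bounds and upper bounds are proved in Section~\ref{sec:proofs}.

\section{Models and Results}\label{sec:results}

\subsection{Atomic Model}

We work in the setting of \cite{BS}. Let $S\subset\R^2$ be a bounded Lipschitz domain. Consider sequences $\eps=\eps_n\to0$ and $h=h_n=(\nu_n-1)\eps_n\to0$ with integers $\nu_n\to\infty$. (For a fixed number of layers one has $h^5/\eps^3\to0$, and \cite{BS} already gives the limit.) The atoms are $\Lambda_n=(\overline S\times[0,h])\cap\eps\Z^3$. A \emph{cell} is an elementary cube of $\eps\Z^3$ in $\R^2\times[0,h]$ with a corner in $\Lambda_n$, and it is \emph{full} if all its corners are in $\Lambda_n$. The set of cell midpoints is $\Lambda_n'$.

Let $Z=(z^1,\dots,z^8)\in\R^{3\times8}$ list the corners of $[-\frac12,\frac12]^3$. For $w\colon\Lambda_n\to\R^3$ put $\vec w(x)=\eps^{-1}(w(x+\eps z^i))_{i=1}^8$. On a full cell, the discrete gradient $\bar\nabla w(x)$ is obtained from $\vec w(x)$ by subtracting the mean of the columns from each column. The interaction energy is
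\[ E_{\rm atom}(w)=\sum_{x\in\Lambda_n'}W(x,\vec w(x)). \]
Here $W(x,\cdot)\ge0$ depends only on the occupied corners and is invariant under translations and rotations. We assume that $W(x,A)\le C|A-Z|^2$ near $Z$, uniformly in $x$ and $n$. On full cells, $W(x,\cdot)$ is a fixed function $W_{\rm cell}$, of class $C^2$ near $Z$, plus a nonnegative surface term in the top and bottom layers. We impose one of the following two conditions on all $A$ whose columns sum to zero, with some $c_0>0$.
\begin{itemize}
\item[{\bf (NG)}] $W_{\rm cell}(-A)=W_{\rm cell}(A)\ge c_0\min\{\dist^2(A,\Oo(3)Z),1\}$.
\item[{\bf (NG$^+$)}] $W_{\rm cell}(A)\ge c_0\min\{\dist^2(A,\SO(3)Z),1\}$.
\end{itemize}
The first is the no-growth condition of \cite[Section~2.4]{BS}. As there, it comes with a non-penetration term
\[ E_{\rm nonpen}(w)=\sum_{x,\bar x\in\Lambda_n,\ x\ne\bar x}V\Big(\frac{w(x)}\eps,\frac{w(\bar x)}\eps\Big), \]
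where $V\ge0$, $V(a,b)\ge\gamma>0$ if $|a-b|<\delta_0$, and $V(a,b)=0$ if $|a-b|\ge2\delta_0$, for some $\delta_0\in(0,\frac14]$. The second is the condition in the main theorem of \cite{BS} with the growth removed, and in this case we set $E_{\rm nonpen}=0$. We study
\[ \cE_n(w)=\frac{\eps^3}{h^5}\big(E_{\rm atom}(w)+E_{\rm nonpen}(w)\big),\qquad\text{assuming that}\qquad \kappa_n:=\frac{\eps}{h^4}\to\kappa\in[0,\infty]. \]
For the statements on optimality we also need that bonds can break:
\begin{itemize}
\item[{\bf (B)}] $W(x,A)\le C$ whenever the occupied columns of $A$ have mutual distances at least $1$.
\end{itemize}

\begin{example}\label{ex:pair}
Let $\mathcal B=\{e_1,e_2,e_3,e_1\pm e_2,e_1\pm e_3,e_2\pm e_3\}$ and
\begin{equation}\label{eq:pair}
E_{\rm atom}(w)=\sum_{\xi\in\mathcal B}\ \sum_{x,\,x+\eps\xi\in\Lambda_n}V_\xi\Big(\frac{|w(x+\eps\xi)-w(x)|}{\eps}-|\xi|\Big)+\sum_{\text{full cells}}\chi(\bar\nabla w),
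\end{equation}
where $V_\xi=V_1$ if $|\xi|=1$ and $V_\xi=V_2$ otherwise. Suppose that $V_i$ is $C^2$ near $0$, $V_i(0)=0$, $V_i(r)\ge c\min\{r^2,1\}$, and $V_i(r)\to\alpha_i<\infty$ as $r\to\infty$. We share the energy of each bond equally among the cells containing it. A cube is determined up to congruence, also infinitesimally, by its edges and face diagonals. So {\bf (NG)} holds if $\chi=0$. Condition {\bf (NG$^+$)} holds if $\chi$ is an \emph{orientation penalty}: a bounded, nonnegative, rotation invariant function with bounded support, which vanishes near $\SO(3)Z$ and is at least $c>0$ near $-\SO(3)Z$. Lennard-Jones potentials are admissible and satisfy {\bf (B)}.
\end{example}

\subsection{Rescaling and Convergence of Displacements}

Write $x=(x',x_3)$, $\Omega=S\times(0,1)$ and $H=\diag(1,1,h)$. The scaled displacement of a map $y\colon S\times(0,h)\to\R^3$ is
\[ U[y](x)=h^{-2}H\big(y(Hx)-Hx\big)=\Big(\frac{y'(Hx)-x'}{h^2},\frac{y_3(Hx)-hx_3}{h}\Big),\qquad x\in\Omega. \]
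For a lattice deformation $w$, let $\tilde w$ be its trilinear interpolation on full cells and the identity elsewhere, and put $U[w]=U[\tilde w]$.

Let $\cA$ be the set of measurable pairs $(u,v)\colon S\to\R^2\times\R$ for which $v$ has an approximate gradient $\nabla v$ almost everywhere. We write $w_n\to(u,v)$ if
\begin{equation}\label{eq:conv}
U[{R_n^*}^Tw_n-c_n]\to U^{u,v}:=\big(u-(x_3-\tfrac12)\nabla v,\ v\big)\quad\text{in measure on }\Omega
\end{equation}
for some $c_n\in\R^3$ and $R_n^*\in\SO(3)$. Under {\bf (NG)} we allow $R_n^*\in\Oo(3)$. We say that the $\Gamma$-limit at $(u,v)$ is $E\in[0,\infty]$ if $\liminf\cE_n(w_n)\ge E$ whenever $w_n\to(u,v)$ and, in case $E<\infty$, one such sequence has $\cE_n(w_n)\to E$. Our recovery sequences will all have $R_n^*=\Id$ and $c_n=0$.

\subsection{The $\Gamma$-convergence result}

Let $Q_{\rm cell}(A)=D^2W_{\rm cell}(Z)[A,A]$ and, for $G\in\R^{2\times2}$,
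\begin{equation}\label{eq:Q2}
Q_2(G)=\min_{b\in\R^3}Q_{\rm cell}\bigg(\begin{pmatrix}G&0\\0&0\end{pmatrix}Z+(b\otimes e_3)Z\bigg).
\end{equation}
The form $F\mapsto Q_{\rm cell}(FZ)$ depends only on $\sym F$ and is positive definite on symmetric matrices. Hence the minimizer $b=b(G)$ is unique and linear in $G$. With $e(u)=\sym\nabla u$, the von-K\'arm\'an energy is
\[ E_{\rm vK}(u,v)=\int_S\tfrac12Q_2(G_1)+\tfrac1{24}Q_2(G_2)\,dx',\qquad G_1=e(u)+\tfrac12\nabla v\otimes\nabla v,\quad G_2=-\nabla^2v. \]
Let $\cW=W^{1,2}(S;\R^2)\times W^{2,2}(S)$.

\begin{theorem}\label{thm:main}
Assume {\bf (NG)} or {\bf (NG$^+$)}.

{\rm a)} Let $\kappa=\infty$. Every sequence with $\cE_n(w_n)\le C$ has a subsequence that converges to an element of $\cW$. The $\Gamma$-limit of $\cE_n$ is $E_{\rm vK}$ on $\cW$ and $\infty$ on $\cA\setminus\cW$.

{\rm b)} Let $0<\kappa<\infty$. The $\Gamma$-limit is still $E_{\rm vK}$ on $\cW$. However, if {\bf (B)} holds, there are sequences of bounded energy with limits outside $\cW$, and others without any convergent subsequence.

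{\rm c)} Let $\kappa=0$ and assume {\bf (B)}. Then the $\Gamma$-limit is $0$ on all of $\cA$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item In \cite{BS} the thickness averages of the displacements converge weakly in $W^{1,2}_{\rm loc}$. This topology cannot be kept beyond the range treated there. If {\bf (B)} holds and $h^5/\eps^3\ge c>0$, one atom can be moved arbitrarily far at bounded cost.
\item For the same reason, dead loads make the energy unbounded from below. We omit them, as does the result of \cite{BS} for the unconstrained energy under {\bf (NG)}.
\end{enumerate}
\end{remark}

\subsection{The $\Gamma$-convergence result at the threshold}

We use the spaces $SBV$ and $GSBV$ of \cite{AFP} and the space $GSBD$ of \cite{DM}. A superscript $2$ means that the jump set $J_f$ has finite Hausdorff measure of codimension one and that $\nabla f$, or $e(f)$ in the case of $GSBD$, is square integrable.

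Let $\cG$ consist of those $(u,v)\in\cA$ for which $\nabla v\in GSBV^2(S;\R^2)$ and
\[ \one_{S_M}u\in GSBD^2(S),\qquad\one_{S_M}v\in GSBV^2(S),\qquad S_M:=\{|\nabla v|<M\}, \]
for almost every $M>0$. The truncation is needed because $\nabla v$ need not be square integrable on a cracked plate. It defines $e(u)$ almost everywhere, so that $E_{\rm vK}$ extends to $\cG$, with $\nabla^2v=e(\nabla v)$. The \emph{crack set} $J=J(u,v)$ consists of $J_{\nabla v}$ and of those jump points of $u$ or $v$ at which $\nabla v$ has a finite approximate limit. It is countably rectifiable, and we denote its normal by $\bn\in\R^2\times\{0\}$.

\begin{theorem}\label{thm:critical}
Let $0<\kappa<\infty$, let $E_{\rm atom}$ be given by \eqref{eq:pair} with an orientation penalty, and let $E_{\rm nonpen}=0$. Then the $\Gamma$-limit of $\cE_n$ is $\infty$ on $\cA\setminus\cG$, and on $\cG$ it is
\[ E_{\rm vK}(u,v)+\kappa\int_{J(u,v)}\varphi(\bn)\,d\Hm^1, \]
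where, with $\alpha_\xi=\lim_{r\to\infty}V_\xi(r)$,
\[ \varphi(\bn)=\sum_{\xi\in\mathcal B}\alpha_\xi|\xi\cdot\bn|=(\alpha_1+2\alpha_2)(|\bn_1|+|\bn_2|)+\alpha_2(|\bn_1+\bn_2|+|\bn_1-\bn_2|). \]
If $\cE_n(w_n)\le C$ and $U[w_n]$ is bounded in measure, then a subsequence of $(w_n)$ converges.
\end{theorem}

Here $(f_n)$ is \emph{bounded in measure} if $\lim_{t\to\infty}\limsup_n|\{|f_n|>t\}|=0$.

\begin{remark}
A fold, across which only $\nabla v$ jumps, costs as much as a crack. Neither the model in Theorem~\ref{thm:critical} nor its limit prevents the two sides of a crack from overlapping. For general cell energies, or with the non-penetration term, we do not identify the surface energy at the threshold.
\end{remark}

\section{Preparations}\label{sec:prep}

Besides slicing and the coarea formula (see \cite{AFP,DM}), we use three published results. In each of them $D\subset\R^d$ is a bounded Lipschitz domain and $d\ge2$.
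\begin{itemize}
\item[(R1)] For $z\in W^{1,2}(D;\R^d)$ there is a rigid motion $a(x)=Rx+c$, $R\in\SO(d)$, with $\|z-a\|_{W^{1,2}}\le C(D)\|\dist(\nabla z,\SO(d))\|_{L^2}$ \cite[Theorem~3.1]{FJM02}.
\item[(R2)] Let $(f_n)\subset GSBV^2(D)$ be bounded in measure, with $\|\nabla f_n\|_{L^2}+\Hm^{d-1}(J_{f_n})\le C$. Then a subsequence converges in measure to some $f\in GSBV^2(D)$, the gradients converge weakly in $L^2$, and the measure of the jump set is lower semicontinuous on every open subset \cite[Theorem~4.36]{AFP}. The same holds in $GSBD^2(D)$ with $e(f_n)$ in place of $\nabla f_n$ \cite[Theorem~11.3]{DM}.
\item[(R3)] If $f\in GSBD^2(D)$ and $\Hm^{d-1}(J_f)=0$, then $f\in W^{1,2}(D;\R^d)$ \cite[Theorem~1.2]{CCS}.
\end{itemize}
We write $\Hm^{d-1}_\infty$ for the Hausdorff content and $\cM$ for the maximal operator, applied to functions extended by zero. For a deformation $y$ we abbreviate $g=\dist(\nabla y,\SO(d))$.

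\subsection{Rigidity for Small Jump Sets}

We begin with three linear estimates. Part b) is a weak form of the inequality of \cite{CCF}, and we follow their slicing idea.

\begin{lemma}\label{lem:linear}
For $\tau\in(0,1)$ there are $\theta,C>0$, depending only on $\tau$ and $d$, with the following property. Let $D\subset\R^d$ be open and convex, contain a ball of radius $r$, and have diameter at most $8r$. Let $K$ be a Borel set with $\Hm^{d-1}_\infty(K)\le\theta r^{d-1}$, and put $[\phi]=r^{-d}\int_{D\setminus K}|\phi|$. Then each of the following estimates holds outside a subset of $D$ of measure at most $\tau|D|$.

{\rm a)} If $f$ is in $SBV$ or $GSBV^2$ and $J_f\subset K$, then $|f-c|\le Cr[\nabla f]$ for a constant $c$.

{\rm b)} If $f\colon D\to\R^d$ is in $SBV$ or $GSBD^2$ and $J_f\subset K$, then $|f(x)-Ax-c|\le Cr[e(f)]$ for a skew symmetric $A$ and a constant $c$.

{\rm c)} If $f,\nabla f\in GSBV^2$ and $J_f\cup J_{\nabla f}\subset K$, then $|f-\ell|\le Cr^2[\nabla^2f]$ for an affine $\ell$.
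\end{lemma}

\begin{proof}
Let $r=1$ and let $\phi$ be the derivative on the right-hand side. Call $(x,\bar x)\in D^2$ good if the segment $[x,\bar x]$ misses $K$, the slicing theorems apply to it, and the mean of $|\phi|$ over it is at most $T[\phi]$. Fixing $\bar x-x$ and integrating over $x$ shows that the other pairs have measure at most $C(\theta+1/T)$. We take $\theta$ small and $T$ large. For a) and c), choose a point that forms a good pair with most other points, and integrate along the segments.

For b), pick $x_0,\dots,x_d$ at random from small fixed balls about the vertices of a regular simplex in the given unit ball. With positive probability all pairs $(x_k,x_l)$, $k\ne l$, are good, and every $x$ outside a set of measure $\tau|D|$ forms a good pair with each $x_k$. Good pairs satisfy
\[ |(f(x)-f(\bar x))\cdot(x-\bar x)|\le CT[\phi]. \]
So the affine interpolation of $f$ at $x_0,\dots,x_d$ has symmetrized gradient at most $CT[\phi]$. After subtracting a map $Ax+c$ with $A$ skew, we have $|f(x_k)|\le CT[\phi]$ for all $k$. For $x$ as above it follows that $|f(x)\cdot(x-x_k)|\le CT[\phi]$ for all $k$. Taking differences in $k$ gives $|f(x)|\le CT[\phi]$.
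\end{proof}

The next lemma is the central step. Its point is that the jump set affects only the exceptional set and not the size of the error.

\begin{lemma}\label{lem:key}
For $\tau\in(0,1)$ there are $\theta,C>0$ with the following property. Let $B\subset\R^d$ be a ball of radius $r$, let $y\in SBV(B;\R^d)$ satisfy $\Hm^{d-1}(J_y)\le\theta r^{d-1}$, and let $\lambda>r^{-d}\int_Bg$. Then there is a rigid motion $a$ with
\[ |\{x\in B:|y(x)-a(x)|>Cr\lambda\}|\le\tau|B|. \]
\end{lemma}

\begin{proof}
Let $B$ be the unit ball. We may assume that $\lambda$ is below a small constant $\lambda_0(\tau,d)$. Otherwise Lemma~\ref{lem:linear}a) and $|\nabla y|\le\sqrt d+g$ give the claim with a translation $a$.

\emph{Step 1: Lipschitz truncation.} For a small $\theta_0=\theta_0(d)$ let
\[ K_1=\{x\in B:\Hm^{d-1}(J_y\cap B_\rho(x))>\theta_0\rho^{d-1}\text{ for some }\rho>0\},\qquad K_2=B\cap\{\cM g>1\}. \]
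By Vitali's lemma, $\Hm^{d-1}_\infty(K_1)+|K_1|\le C\theta$ and $|K_2|\le C\lambda$. If $x\in B\setminus(K_1\cup K_2)$ and $\rho\le4$, Lemma~\ref{lem:linear}a) gives a constant $c_{x,\rho}$ such that $|y-c_{x,\rho}|\le C\rho$ on all but a small fraction of $B\cap B_\rho(x)$. These sets overlap. Thus $|c_{x,\rho}-c_{\bar x,\rho/2}|\le C\rho$ for any two such points with $|x-\bar x|\le\rho/2$. Summing over dyadic radii, we see that $y$ is $C(d)$-Lipschitz on its Lebesgue points outside $K_1\cup K_2$. A Lipschitz extension $z$ from this set satisfies
\begin{equation}\label{eq:trunc}
\int_{B\setminus K_1}\dist(\nabla z,\SO(d))\le C\lambda,\qquad\int_B\dist^2(\nabla z,\SO(d))\le C(\lambda+\theta).
\end{equation}
By (R1), after composing $y$ and $z$ with a rigid motion, $\|z-\id\|_{W^{1,2}}^2\le C(\lambda+\theta)$. We add $t\,\id$ to $z$, with a generic $t\in(0,\lambda)$, so that $\det(\Id+\nabla z)\ne0$ a.e. The estimates persist, and $|z-y|\le\lambda$ outside $K_1\cup K_2$. Put
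\[ m=\tfrac12(\id+z),\qquad f=z-\id. \]
In view of the Lipschitz bound,
\begin{equation}\label{eq:beta}
\|m-\id\|_{L^\infty(B)}+\|\det\nabla m-1\|_{L^1(B)}\le\beta,
\end{equation}
where $\beta>0$ is as small as we wish if $\theta$ and $\lambda_0$ are small.

\emph{Step 2: Midpoint coordinates.} On $B'=B_{1-2\beta}(0)$ define
\[ F(\xi)=\sum_{x\in B,\ m(x)=\xi}\sgn(\det\nabla m(x))\,f(x). \]
If $\phi\in C_c^\infty(B')$, then $\phi\circ m$ has compact support in $B$. The area formula and Piola's identity give
\[ \int_{B'}F_i\,\partial_j\phi\,d\xi=\int_Bf_i\,(\partial_j\phi)(m)\det\nabla m\,dx=-\int_B\phi(m)\,(\nabla f\adj\nabla m)_{ij}\,dx. \]
So $DF$ is the image under $m$ of the measure $\nabla f\adj\nabla m\,dx$. This image is absolutely continuous because $\det\nabla m\ne0$ a.e., and hence $F\in W^{1,1}(B';\R^d)$.

The polynomial $R\mapsto\sym\big((R-\Id)\adj(R+\Id)\big)$ vanishes on $\SO(d)$. Indeed, the Cayley transform $(R-\Id)(R+\Id)^{-1}$ is skew symmetric on the dense set of rotations where it is defined. Since $\nabla z$ is bounded, we obtain $|\sym(\nabla f\adj\nabla m)|\le C\dist(\nabla z,\SO(d))$. With $K=m(K_1)$, \eqref{eq:trunc} yields
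\[ \Hm^{d-1}_\infty(K)\le C\theta,\qquad\int_{B'\setminus K}|e(F)|\le C\lambda. \]
By Lemma~\ref{lem:linear}b), there are a skew symmetric $A$ and a constant $c$ such that
\begin{equation}\label{eq:Flin}
|F(\xi)-A\xi-c|\le C\lambda
\end{equation}
outside a subset of $B'$ of measure at most $\frac\tau2|B|$.

\emph{Step 3: Return to the reference coordinates.} By \eqref{eq:beta}, $m$ has degree one over $B'$. So the number $N(\xi)$ of preimages is at least one there, while $\int_{B'}N\le|B|+\beta$. Consequently, outside a set of measure $C\beta$, a point $\xi\in B'$ has exactly one preimage $x$, and $F(\xi)=f(x)$. Let $E$ be the set of those points of this kind that satisfy \eqref{eq:Flin}. The area formula and \eqref{eq:beta} give
\[ |B\cap m^{-1}(E)|\ge|E|-\beta\ge(1-\tfrac\tau2)|B|-C\beta. \]
For $x\in B\cap m^{-1}(E)$, estimate \eqref{eq:Flin} reads
\[ |(\Id-\tfrac12A)z(x)-(\Id+\tfrac12A)x-c|\le C\lambda. \]
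The inverse of $\Id-\frac12A$ has operator norm at most $1$, and $(\Id-\frac12A)^{-1}(\Id+\frac12A)\in\SO(d)$. Thus $z$ is within $C\lambda$ of a rigid motion on this set. It remains to discard $K_1\cup K_2$.
\end{proof}

\begin{theorem}\label{thm:rigidity}
Let $d\ge2$ and let $D\subset\R^d$ be a bounded Lipschitz domain. For every $y\in SBV^2(D;\R^d)$ there are a countable union $\omega$ of balls with radii $r_i$, a map $z\in W^{1,2}(D;\R^d)$ with $z=y$ a.e.\ on $D\setminus\omega$, and a rigid motion $a$ such that
\begin{gather*}
\sum_ir_i^{d-1}\le C\Hm^{d-1}(J_y),\\
\|\nabla z-\nabla a\|_{L^2(D)}+\frac{\|z-a\|_{L^2(D)}}{\diam D}\le C\|\dist(\nabla y,\SO(d))\|_{L^2(D)}.
\end{gather*}
The constant depends only on $D$ and is invariant under translations and dilations.
\end{theorem}

\begin{proof}
We use a Whitney extension. Let $\diam D=1$. Recall two standard properties of Lipschitz domains. There are $L,L'\ge1$ such that, for $x\in\overline D$ and $0<\rho\le1$, the set $D\cap B_\rho(x)$ contains a ball of radius $\rho/L$. Moreover, any two balls of radius at least $\rho/(2L)$ in $D\cap B_{4\rho}(x)$ are the ends of a chain of at most $L'$ balls in $D\cap B_{L'\rho}(x)$, in which consecutive balls share at least the fraction $1/L'$ of the volume of each.

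For a small $\theta_1=\theta_1(D)$ consider the closed set
\[ E=\{x\in\overline D:\Hm^{d-1}(J_y\cap B_\rho(x))\le\theta_1\rho^{d-1}\text{ for all }\rho>0\}. \]
Vitali's lemma covers $\overline D\setminus E$ by a set $\omega$ as required. If $|E|=0$, take $z=a=\id$.

Otherwise fix $k\in\N$ and put $\rho(x)=\frac1{10}\max\{\dist(x,E),1/k\}$. Choose finitely many $x_j\in\overline D$ and a smooth partition of unity $(\psi_j)$ on $\overline D$ with bounded overlap, where $\psi_j$ is supported in $B_{2\rho(x_j)}(x_j)$ and $|\nabla\psi_j|\le C/\rho(x_j)$. Let $B_j$ be a ball of radius $\rho(x_j)/L$ in $D\cap B_{\rho(x_j)}(x_j)$.

Every $B_{L'\rho(x)}(x)$ lies in a ball of radius $(L'+10)\rho(x)$ centered on $E$. If $\theta_1$ is small, Lemma~\ref{lem:key} with $\tau=1/(4L')$ therefore applies to the $B_j$ and to all balls in the chains belonging to $x$ and $\rho(x)$. On a ball $B$ of radius $r$ we use it with $\lambda=r^{-d}\int_Bg+1/k$. Let $a_j$ be the rigid motion obtained on $B_j$. An affine map that is small on a fixed fraction of a ball is comparably small on any fixed multiple of the ball. Following the chains, we find
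\begin{equation}\label{eq:chain}
\sup_{B_{\rho(x)}(x)}|a_i-a_j|\le C\rho(x)\big(\cM g(x)+1/k\big)
\end{equation}
whenever $x$ is in the supports of $\psi_i$ and $\psi_j$. Hence $z_k=\sum_j\psi_ja_j$ satisfies
\[ \dist(\nabla z_k,\SO(d))\le C(\cM g+1/k)\quad\text{in }D. \]
By (R1) and the maximal theorem, $\|z_k-a^k\|_{W^{1,2}}\le C(\|g\|_{L^2}+1/k)$ for rigid motions $a^k$.

Let $x\in E\cap D$ be a Lebesgue point of $y$ with $\cM g(x)<\infty$. Then $\rho(x)=1/(10k)$. For large $k$, \eqref{eq:chain} also holds with the rigid motion of $B_{\rho(x)}(x)$ in place of $a_i$, and the value of that motion at $x$ tends to $y(x)$. So $z_k\to y$ a.e.\ on $E$. Since $|E|>0$, the $a^k$ are bounded. We let $z$ and $a$ be weak limits of $z_k$ and $a^k$ along a subsequence.
\end{proof}

\subsection{Rotation Fields and Piecewise Rigidity}

Now let $d=3$. A union of balls with radii $r_i\le Cr$ and $\sum r_i^2\le s$ has perimeter at most $Cs$ and volume at most $Crs$. Its projection to a plane has area at most $Cs$.

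\begin{lemma}\label{lem:field}
Let $D$ be a box made of cubes of a grid of side $r$, and let $y\in SBV^2(D;\R^3)$. There are a continuous map $R\colon D\to\R^{3\times3}$, trilinear on each cube and with $|R|\le\sqrt3$, and a union $\omega$ of balls with radii $r_i\le Cr$, such that
\[ \|\nabla y-R\|_{L^2(D\setminus\omega)}+r\|\nabla R\|_{L^2(D\setminus\omega)}\le C\|g\|_{L^2(D)}. \]
The sum of $r_i^2$ over the balls meeting any given set is at most $C$ times the area of the part of $J_y$ within distance $Cr$ of that set. The constants are absolute. If $D$ has height $r$, then $R$ is independent of $x_3$.
\end{lemma}

\begin{proof}
For a grid vertex $k$, let $D_k$ be the box formed by the adjacent cubes of $D$. Theorem~\ref{thm:rigidity} on $D_k$ gives a rotation $R_k$ and a union $\omega_k$ of balls meeting $D_k$; equal boxes are given the same data. Fix $\theta$ so small that $|\omega_k|\le r^3/16$ if $\Hm^2(J_y\cap D_k)\le\theta r^2$. For all other vertices, replace $\omega_k$ by one ball of radius $2r$ containing $D_k$. Let $\omega=\bigcup_k\omega_k$, and let $R$ interpolate the $R_k$.

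If a cube is not contained in $\omega$, the sets $\omega_k$ of its eight vertices miss at least half of it. Hence $r^3|R_k-R_l|^2\le C\int_{D_k\cup D_l}g^2$ for any two of these vertices. Summing over the cubes gives the claim.
\end{proof}

The next proof cuts along level sets of approximate rotations, as in \cite{Fri}, but does so on two scales.

\begin{lemma}\label{lem:piecewise}
Let $D=(0,L)^2\times(0,1)$ with $L\in\N$, and let $0<\delta\le1$. Suppose that $y\in SBV^2(D;\R^3)$ is bounded, $\|\nabla y\|_{L^\infty}+\Hm^2(J_y)\le M$ and $\|g\|_{L^2}\le\delta$. Then there are a finite partition $(P_i)$ of $D$ and rigid motions $a_i$ such that
\[ \sum_i\Per(P_i)\le C,\qquad|y-a_i|\le C\delta^{5/7}\ \text{ on }P_i, \]
where $C=C(L,M)$.
\end{lemma}

\begin{proof}
Let $f\in SBV\cap L^\infty$ and $\|\nabla f\|_{L^1}\le s$ with $s>0$. By the coarea formula, we can round the components of $f$ to suitable translates of $s\Z$ so that the resulting map $\bar f$ satisfies $|f-\bar f|\le Cs$ and $\Hm^2(J_{\bar f}\setminus J_f)\le C$.

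Apply Lemma~\ref{lem:field} with grid sizes $r_1\sim\delta^{2/7}$ and $r_2\sim\delta^{5/7}$, both reciprocals of integers. This gives $R^j$ and $\omega^j$ with $\Per(\omega^j)\le C$ and $|\omega^j|\le Cr_j$. The maps $f_1=\one_{D\setminus\omega^1}R^1$ and $f_2=\one_{\omega^1\setminus\omega^2}R^2$ have jump sets of bounded area, and
\[ \|\nabla f_1\|_{L^1}\le C\delta/r_1\le C\delta^{5/7},\qquad\|\nabla f_2\|_{L^1}\le Cr_1^{1/2}\delta/r_2\le C\delta^{3/7}. \]
Let $R$ be $\bar f_1$ on $D\setminus\omega^1$, $\bar f_2$ on $\omega^1\setminus\omega^2$, and $\Id$ on $\omega^1\cap\omega^2$. Then $R$ takes finitely many values, $\Hm^2(J_R)\le C$, and
\[ \|\nabla y-R\|_{L^1}\le C(\delta+\delta^{5/7}+r_1\delta^{3/7}+r_2)\le C\delta^{5/7}. \]
Since $\dist(R,\SO(3))\le|R-\nabla y|+g$, this remains true if each value of $R$ is replaced by a nearest rotation. Finally, round $y(x)-R(x)x$ with $s=C\delta^{5/7}$. The $P_i$ are the joint level sets of the result and of $R$.
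\end{proof}

\subsection{Modification of Lattice Deformations}\label{sec:modify}

Let $\kappa>0$ and $\cE_n(w_n)\le C$, and fix a small $\eta>0$. A full cell is \emph{positive} if $\bar\nabla w_n$ is within $\eta$ of $\SO(3)Z$. Under {\bf (NG)}, it is \emph{negative} if $\bar\nabla w_n$ is within $\eta$ of $-\SO(3)Z$. All other full cells are \emph{bad}. A face shared by a positive and a negative cell is \emph{mixed}.

Each bad cell carries a fixed amount of energy. As observed in \cite{BS}, so does each mixed face. Indeed, the two orthogonal matrices nearly agree on the face, so they are nearly opposite on its normal. Two atoms of these cells then have distance at most $C\eta\eps<\delta_0\eps$. There are thus at most $Ch^5/\eps^3$ bad cells and mixed faces.

Define $y_n$ on $\R^2\times(0,h)$ by
\[ y_n=\tilde w_n\ \text{ on positive cells},\qquad y_n=(\tilde w_n',h-\tilde w_{n,3})\ \text{ on negative cells}, \]
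and $y_n=\id$ elsewhere. On a full cell, $|\nabla\tilde w_n-F|\le C|\bar\nabla w_n-FZ|$ for every matrix $F$. Therefore $|\nabla y_n|\le C$ and $\int\dist^2(\nabla y_n,\SO(3))\le Ch^5$. The jump set has area at most $Ch^5/\eps=Ch/\kappa_n$, apart from faces of total area $Ch$ within distance $C\eps$ of $\partial S\times(0,h)$.

Apply Lemma~\ref{lem:field} with the grid $h\Z^3$ on a box of height $h$ containing the plate. This gives a field $R_n(x')$ and a set $\omega_n$. To $\omega_n$ we add a ball of radius $\eps$ around each cell that is bad, is not full, or has a mixed face. Then $J_{y_n}\subset\omega_n$, and the radii satisfy $r_i\le Ch$ and $\sum r_i^2\le Ch$.

We transfer cells and $\omega_n$ to $\Omega$ by $H^{-1}$ without changing notation. This multiplies volumes by $1/h$ and areas by at most $1/h$. With
\[ Y_n=U[y_n],\qquad F_n=\nabla y_n(H\,\cdot),\qquad A_n=(R_n-\Id)/h, \]
we obtain
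\begin{gather}
\|F_n-R_n\|_{L^2(\Omega\setminus\omega_n)}+\|\dist(F_n,\SO(3))\|_{L^2(\Omega)}\le Ch^2,\qquad\|\nabla A_n\|_{L^2(\Omega\setminus\omega_n)}\le C,\label{eq:basic}\\
\Hm^2\big((J_{Y_n}\cup\partial^*\omega_n)\cap\Omega\big)\le C,\qquad\Hm^2\big((J_{Y_n}\cup\partial^*\omega_n)\cap(S'\times(0,1))\big)\le C/\kappa_n.\label{eq:area}
\end{gather}
The last bound holds for every $S'\Subset S$ once $n$ is large. The vertical projection of $\omega_n$ has area at most $Ch$. In particular, $|\omega_n\cap\Omega|\to0$.

\section{Proofs}\label{sec:proofs}

In Sections~\ref{sec:compact} and~\ref{sec:lower} we assume $\kappa>0$ and $\cE_n(w_n)\le C$. The energy bounds used there are unaffected by the changes of frame allowed in \eqref{eq:conv}, so we apply these freely.

\subsection{Compactness}\label{sec:compact}

Put $X_n=(hY_n',Y_{n,3})$, $B_n=(F_n-\Id)/h$ and $\Theta_n=(F_n^TF_n-\Id)/(2h^2)$. As $F_n$ is uniformly bounded, $\Theta_n$ is bounded in $L^2(\Omega)$. We have
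\begin{equation}\label{eq:ident}
\nabla X_n=B_nH,\qquad\nabla Y_n=h^{-1}HB_nH,\qquad\sym B_n=h\big(\Theta_n-\tfrac12B_n^TB_n\big).
\end{equation}
For $M>0$ let $\Omega_n^M=\{x\in\Omega\setminus\omega_n:|A_n|<\sqrt2M\}$. On this set $|B_n|^2\le4M^2+C|F_n-R_n|/h^2$, because $F_n-R_n$ is bounded. Hence
\begin{equation}\label{eq:Mbounds}
\|\nabla X_n\|_{L^2(\Omega_n^M)}+\|B_n^TB_n\|_{L^2(\Omega_n^M)}+\|e(Y_n)\|_{L^2(\Omega_n^M)}\le C(M).
\end{equation}
By the coarea formula and \eqref{eq:basic},
\begin{equation}\label{eq:coarea}
\int_0^\infty p_n(M)\,dM\le C,\qquad p_n(M):=\Hm^2\big((\Omega\cap\partial^*\Omega_n^M)\setminus\partial^*\omega_n\big).
\end{equation}
A double prime will denote the upper left $2\times2$ block of a matrix.

\begin{proposition}\label{prop:structure}
Suppose that $Y_n$ is bounded in measure. Then there is $(u,v)\in\cG$ such that, along a subsequence,
\[ Y_n\to U^{u,v}\quad\text{and}\quad A_n\to e_3\otimes\nabla v-\nabla v\otimes e_3\quad\text{in measure}, \]
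and $\Theta_n\wto\Theta$ in $L^2$ with $\Theta''=G_1+(x_3-\frac12)G_2$. If $\kappa=\infty$, then $(u,v)\in\cW$.
\end{proposition}

\begin{proof}
\emph{Step 1: $A_n$ is bounded in measure.} Let $i\in\{1,2\}$ and $s>0$. By the bounds on the radii, the points $x\in\Omega$ for which $[x,x+se_i]$ leaves $\Omega\setminus\omega_n$ have measure at most $C(s+h)$. At the other points,
\[ X_n(x+se_i)-X_n(x)-sA_n(x)e_i=\int_0^s\big(B_n(x+te_i)-A_n(x)\big)e_i\,dt, \]
and the right-hand side is bounded in $L^1$ by \eqref{eq:basic}. Since $s$ is arbitrary, the first two columns of $A_n$ are bounded in measure. So is the third, because $\|\dist(R_n,\SO(3))\|_{L^2(\Omega\setminus\omega_n)}\le Ch^2$ and the third column of a rotation is the cross product of the first two.

\emph{Step 2: Convergence.} Applying (R2) to $\one_{\Omega\setminus\omega_n}A_n$, we may assume that $A_n\to A$ in measure, where $A\in GSBV^2$ is independent of $x_3$. We may also assume $\Theta_n\wto\Theta$. By \eqref{eq:coarea} and Fatou's lemma, $p(M)=\liminf_np_n(M)$ is integrable. For almost every $M$, (R2) therefore applies to $\one_{\Omega_n^M}Y_n$ along a subsequence. The same is true starting from any subsequence, and $\limsup_n|\Omega\setminus\Omega_n^M|\to0$ as $M\to\infty$. So a diagonal subsequence of $Y_n$ converges in measure to some $Y$. We keep this subsequence and define $p$ with respect to it.

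\emph{Step 3: Identification.} By \eqref{eq:basic}, $B_n\to A$ in measure, and $A$ is skew symmetric by \eqref{eq:ident}. On vertical lines that miss $\omega_n$ we have $\partial_3Y_n=HB_ne_3$, and $\|B_n-A_n\|_{L^2(\Omega\setminus\omega_n)}\le Ch$. The other vertical lines have vanishing measure. Consequently
\[ Y=\big(u+(x_3-\tfrac12)(A_{13},A_{23}),\ v\big) \]
for some functions $u,v$ of $x'$.

Let $S_M=\{|A|<\sqrt2M\}$. For almost every $M$ we have $\one_{\Omega_n^M}\to\one_{S_M}$ in measure and $\one_{\Omega_n^M}B_n\to\one_{S_M}A$ in $L^2$. Applying (R2) to $\one_{\Omega_n^M}X_n$ shows that $\one_{S_M}(0,0,v)\in GSBV^2$, with gradient $\one_{S_M}A\diag(1,1,0)$. Thus $A=e_3\otimes\nabla v-\nabla v\otimes e_3$, $Y=U^{u,v}$ and $S_M=\{|\nabla v|<M\}$. Applying (R2) to $\one_{\Omega_n^M}Y_n$, and using \eqref{eq:ident} and \eqref{eq:Mbounds}, shows that $\one_{S_M}Y\in GSBD^2(\Omega)$ with
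\begin{equation}\label{eq:eY}
e(\one_{S_M}Y)=\one_{S_M}\begin{pmatrix}\Theta''-\frac12\nabla v\otimes\nabla v&0\\0&0\end{pmatrix}.
\end{equation}
Adding $(x_3-\frac12)\one_{S_M}(\nabla v,0)\in SBV^2$ gives $\one_{S_M}(u,v)\in GSBD^2(\Omega)$. This map is independent of $x_3$, so $\one_{S_M}u\in GSBD^2(S)$. Hence $(u,v)\in\cG$, and \eqref{eq:eY} is the formula for $\Theta''$.

\emph{Step 4: The case $\kappa=\infty$.} By \eqref{eq:area} and (R2), the jump set of $A$ is negligible. So $\nabla v\in W^{1,2}(S)\subset L^4(S)$ by (R3), and \eqref{eq:eY} is bounded in $L^2$ uniformly in $M$. In the same way, the jump set of $\one_{S_M}Y$ has area at most $p(M)$. Let $M\to\infty$ along a sequence with $p(M)\to0$. Then (R2) and (R3) give $Y\in W^{1,2}(\Omega;\R^3)$, and so $(u,v)\in\cW$.
\end{proof}

Under {\bf (NG$^+$)} there are no negative cells, so $Y_n=U[w_n]$ outside $\omega_n$. This proves the last assertion of Theorem~\ref{thm:critical}.

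\begin{proof}[Proof of compactness in Theorem~\ref{thm:main}a)]
The union of the negative cells has perimeter $o(1)$ in each $S'\times(0,1)$, $S'\Subset S$. As $S$ is connected, its indicator function tends to $0$ or $1$ along a subsequence. Replacing $w_n$ by $-w_n$ if necessary, we may assume that it tends to $0$. Then $y_n=\tilde w_n$ outside a vanishing fraction of the plate. By Proposition~\ref{prop:structure}, it suffices to make $Y_n$ bounded in measure by composing $y_n$ with rigid motions.

We use the following observation. Suppose that for each $\sigma>0$ there are sets $\Omega_n\subset\Omega$ such that $\nabla f_n$ is bounded in $L^2(\Omega_n)$. Suppose also that $|\Omega\setminus\Omega_n|$, and the area of the jump set of $\one_{\Omega_n}f_n\in SBV$ in any given compact subset of $\Omega$, are at most $\sigma$ for large $n$. Then $f_n-c_n$ is bounded in measure for suitable constants $c_n$. With $e(f_n)$ in place of $\nabla f_n$, the same holds for suitable infinitesimal rigid motions $c_n$. To see this, cover most of $\Omega$ by a connected finite union of balls compactly contained in $\Omega$, and apply Lemma~\ref{lem:linear} on each ball with $\tau$ and $\sigma$ small. The affine maps obtained on overlapping balls, or for different such coverings, differ by amounts bounded in $n$. Indeed, they stay at bounded distance from $f_n$ on common sets whose measure is bounded below.

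Apply this first to $A_n$ with $\Omega_n=\Omega\setminus\omega_n$. We get constant matrices $\bar R_n$ for which $(R_n-\bar R_n)/h$ is bounded in measure. By \eqref{eq:basic}, $\dist(\bar R_n,\SO(3))\le Ch$. After rotating $y_n$ and $R_n$, we may assume that $A_n$ is bounded in measure.

For large $M$, \eqref{eq:coarea} gives $M_n\in(M,2M)$ with $p_n(M_n)\le C/M$. In view of \eqref{eq:Mbounds}, the observation applies to $X_n$ and $Y_n$ with $\Omega_n=\Omega_n^{M_n}$. So, after a translation, $X_n$ and $Y_n-K_nx-c_n$ are bounded in measure, with $K_n$ skew symmetric. Comparing the two shows that the third row of $K_n$ is bounded and that $|K_n''|\le C/h$. After a horizontal translation, $Y_{n,3}$ and $Y_n'-K_n''x'$ are bounded in measure. The rotation $T_n=\exp(h^2K_n'')\in\SO(2)$ equals $\Id+h^2K_n''+O(h^2)$. Therefore
\[ h^{-2}\big(T_n^{-1}y_n'(Hx)-x'\big)=T_n^{-1}\big(Y_n'-K_n''x'+O(1)\big) \]
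is bounded in measure.
\end{proof}

\subsection{Lower bounds}\label{sec:lower}

Let $w_n\to(u,v)$. We may take $R_n^*=\Id$ and $c_n=0$, and assume that $\cE_n(w_n)$ converges, so that we can pass to subsequences freely. Put $U_n=U[w_n]$. Then $Y_n=U_n$ on positive cells, $Y_n=(U_n',1-2x_3-U_{n,3})$ on negative cells, and $Y_n=0$ elsewhere. So Proposition~\ref{prop:structure} applies.

The limits of $Y_{n,3}$ and $U_{n,3}$ do not depend on $x_3$. Hence $Y_{n,3}+U_{n,3}-1+2x_3$ converges in measure to a function that is nonzero almost everywhere. Since it vanishes on negative cells, their total measure tends to zero. Thus the pair in Proposition~\ref{prop:structure} is $(u,v)$. In particular $(u,v)\in\cG$, and $(u,v)\in\cW$ if $\kappa=\infty$. The next proposition completes the proof of the lower bounds in Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:bulk}
We have
\[ \liminf_{n\to\infty}\frac{\eps^3}{h^5}\sum_{\text{\rm positive cells}}W_{\rm cell}(\bar\nabla w_n)\ge E_{\rm vK}(u,v). \]
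\end{proposition}

\begin{proof}
Call a positive cell \emph{regular} if it is contained in $\Omega$ and at least half of it lies outside $\omega_n$. Regular cells fill $\Omega$ up to measure $o(1)$. On each of them, $F_n$ and $R_n$ are polynomials of bounded degree. So \eqref{eq:basic} holds with the union of the regular cells in place of $\Omega\setminus\omega_n$. In particular, the oscillation of $R_n/h^2$ over regular cells is $O(\eps/h)=o(1)$ in $L^2$. Put
\[ T_n=h^{-2}(F_n-R_n),\qquad\bar T_n=h^{-2}(\bar\nabla w_n-R_nZ) \]
on regular cells, and extend these and the strains below by zero. By equivalence of norms on a cell, both sequences are bounded in $L^2$. Let $T$ and $\bar T$ be weak limits.

We claim that $\bar T=TZ$. To each edge $z^l-z^k=e_i$ of the unit cube, associate the difference of the columns $l$ and $k$ of $\bar T_n$. For two parallel edges of a face, these functions are translates of each other by a vector $\eps H^{-1}e_j\to0$. This holds outside a set of measure $o(1)$ and up to the oscillation of $R_n/h^2$. So all four parallel edges give the same weak limit. The cell average of $F_ne_i$ is the mean of the four difference quotients along these edges, and hence this limit is $Te_i$. As the columns of $\bar T$ sum to zero, the claim follows.

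Let $\hat R_n$ be a measurable choice of a nearest rotation to $R_n$. Then $(R_n-\hat R_n)/h^2$ is bounded in $L^2$ on regular cells, and $\hat R_n\to\Id$ boundedly in measure. Along a subsequence, therefore,
\[ h^{-2}(\hat R_n^TF_n-\Id)\wto G,\qquad\bar G_n:=h^{-2}(\hat R_n^T\bar\nabla w_n-Z)\wto GZ \]
for one and the same $G$. Expanding $F_n^TF_n$ shows that $\sym G=\Theta$.

We conclude as in \cite{FJM02,BS}. On regular cells $W_{\rm cell}(\bar\nabla w_n)=W_{\rm cell}(Z+h^2\bar G_n)$. On the set $\{|\bar G_n|\le1/h\}$, whose complement has measure $o(1)$, this equals $\frac12h^4Q_{\rm cell}(\bar G_n)+o(h^4)|\bar G_n|^2$. By weak lower semicontinuity, the limit inferior is at least
\[ \frac12\int_\Omega Q_{\rm cell}(GZ)\,dx\ge\frac12\int_\Omega Q_2(\Theta'')\,dx=E_{\rm vK}(u,v).\qedhere \]
\end{proof}

For the rest of this subsection we are in the setting of Theorem~\ref{thm:critical}, so that $\eps\sim h^4$. We work in the unscaled plate. Extend $w_n$ to a piecewise constant map by $\bar w_n(x)=w_n(\eps\lfloor x/\eps\rfloor)$, and note that $|\bar w_n-y_n|\le C\eps$ on positive cells.

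Fix $L>0$ and a nonzero $\zeta\in\Z^2\times\{0\}$. Call $x$ \emph{cut} if $|\bar w_n(x+\eps\zeta)-\bar w_n(x)|>L\eps$. Call $x$ \emph{intact} if none of the points $x+j\eps\zeta$, with integers $-h/\eps\le j<h/\eps$, is cut. We measure bending and stretching on the scale $h$ by
\[ \Delta_n(x)=\frac{|\bar w_n(x+h\zeta)-2\bar w_n(x)+\bar w_n(x-h\zeta)|}{h}+\Big|\frac{|\bar w_n(x+h\zeta)-\bar w_n(x)|}{h}-|\zeta|\Big|. \]
If $\bar w_n$ is within $\rho$ of a rigid motion at $x$ and $x\pm h\zeta$, then $\Delta_n(x)\le6\rho/h$. The next lemma shows that a typical line without cuts behaves elastically, even if it passes through bad cells.

\begin{lemma}\label{lem:three}
Let $P\Subset S$ be open. There are functions $f_n\ge0$ on $P\times(0,h)$ such that
\[ \int_{P\times(0,h)}f_n^2\,dx\le Ch^5,\qquad\int_{\{x\in P\times(0,h)\text{ \rm intact}\}}\min\{(\Delta_n-f_n)_+,h\}\,dx=o(h^3). \]
\end{lemma}

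\begin{proof}
Consider the cubes $Q$ of the grid $h\Z^3$ that meet $P\times(0,h)$. Let $D_Q$ be the concentric box of height $h$ and width $(2|\zeta|_\infty+1)h$. Let $s_Q$ be $\eps^2h^{-2}$ times the sum of $W_{\rm cell}$ over the cells of $D_Q$. Then, with $g=\dist(\nabla y_n,\SO(3))$,
\[ \sum_Qs_Q\le\frac Ch,\qquad\int_{D_Q}g^2\le Cs_Qh^6,\qquad\Hm^2(J_{y_n}\cap D_Q)+\eps^2\#\{\text{bad cells in }D_Q\}\le Cs_Qh^2. \]
Let $z_Q$, $a_Q$, $\omega_Q$ be given by Theorem~\ref{thm:rigidity} on $D_Q$. For $x\in Q$ and a large constant $C$, set
\[ f_n(x)=\frac Ch\Big(\eps+\sum_{j=-1}^1|z_Q-a_Q|(x+jh\zeta)\Big). \]
The first estimate follows. For the second, fix $\theta\in(0,1)$ and distinguish three kinds of cubes.

There are at most $C\theta/h$ cubes with $s_Q>1/\theta$. They contribute at most $C\theta h^3$.

Suppose that $s_Q\le\theta$. We have $\Delta_n(x)\le f_n(x)$ unless one of the points $x$, $x\pm h\zeta$ lies in $\omega_Q$ or in a bad cell. This excludes a volume of at most $Cs_Q^{3/2}h^3+C\eps s_Qh^2$. So these cubes contribute at most $C(\theta^{1/2}+\eps/h)h^3$.

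There remain at most $C/(\theta h)$ cubes, with $\theta<s_Q\le1/\theta$. It suffices to show that each contributes $o(h^4)$, uniformly for fixed $\theta$. Constants may now depend on $\theta$. Rescale $D_Q$ to unit height and apply Lemma~\ref{lem:piecewise} with $\delta=Ch^{3/2}$. Make each bad cell a separate piece, with a translation as its rigid motion. We obtain a piecewise rigid map $p=\sum_i\one_{P_i}a_i$ on $D_Q$ with
\[ \sum_i\Per(P_i)\le Ch^2,\qquad|\bar w_n-p|\le\rho:=Ch^{2+1/14}. \]

Fix a rigid motion $a$ and put $\phi=\log(\rho+|p-a|)$. If $\nabla a_i=\nabla a$, then $\phi$ is constant on $P_i$. Otherwise $|a_i(x)-a(x)|^2=c^2\dist^2(x,\ell)+c'$ for a line $\ell$ and constants $c>0$, $c'\ge0$. In that case $|\nabla\phi|\le1/\dist(\cdot,\ell)$ on $P_i$. The right-hand side is the divergence of the unit vector field $\nabla\dist(\cdot,\ell)$. In both cases,
\begin{equation}\label{eq:log}
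\int_{P_i}|\nabla\phi|\,dx\le\Per(P_i).
\end{equation}
The points $x$ for which $[x,x+\eps\zeta]$ meets an interface of the partition have volume at most $C\eps h^2$. If such a point is not cut, then $|p(x+\eps\zeta)-p(x)|\le2\rho+L\eps$. Since $\eps\ll\rho$, this gives $|\phi(x+\eps\zeta)-\phi(x)|\le3$. Together with \eqref{eq:log}, we get
\[ \int|\phi(x+\eps\zeta)-\phi(x)|\,dx\le C\eps h^2, \]
where the integral is over all $x\in D_Q\cap(D_Q-\eps\zeta)$ that are not cut. Adding $h/\eps$ translates yields
\[ \int_{\{x\in Q\text{ intact}\}}|\phi(x\pm h\zeta)-\phi(x)|\,dx\le Ch^3. \]

Now take $a=a_i$, so that $\phi=\log\rho$ on $P_i$, and let $T=\frac1{28}\log\frac1h$. For all intact $x\in Q\cap P_i$ outside a set of volume $Ch^3/T$, we have $|p-a_i|\le{\rm e}^T\rho$ at $x\pm h\zeta$. At these points $\Delta_n(x)\le Ch^{1+1/28}$. We use this for the $N=\lfloor\sqrt T\rfloor$ largest pieces. Each other piece has volume at most $Ch^3/N$. By the isoperimetric inequality, their total volume is at most $C\sum|P_i|^{1/3}\Per(P_i)\le CN^{-1/3}h^3$. So $Q$ contributes at most $C(h^{1/28}+N/T+N^{-1/3})h^4=o(h^4)$.
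\end{proof}

\begin{proof}[Proof of the $\liminf$ inequality in Theorem~\ref{thm:critical}]
Call a bond \emph{broken} if its deformed length exceeds $L_0\eps$, where $L_0$ is large. Broken bonds belong to no positive cell. Their energy is at least $(1-o(1))\alpha_\xi$ as $L_0\to\infty$. The measures
\[ \mu_n=\frac{\eps^2}{h}\sum_{(x,\,x+\eps\xi)\text{ broken}}\alpha_\xi\,\delta_{x'} \]
are bounded, and we may assume that they converge weakly$^*$ to a measure $\mu$ on $\overline S$. By Proposition~\ref{prop:bulk}, it suffices to prove that $\mu(S)\ge\int_J\varphi(\bn)\,d\Hm^1$.

\emph{Step 1: Reduction to one direction.} Take integers $m_\xi$ such that $\zeta=\sum_\xi m_\xi\xi$ is horizontal and nonzero, and put $\lambda=\max_\xi|m_\xi|/\alpha_\xi$. Let $J^\zeta$ consist of the points of $J_{\nabla v}$ at which $\nabla v\cdot\zeta$ jumps, and of the other points of $J$ at which $v$ or $u\cdot\zeta$ jumps. We will show that
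\begin{equation}\label{eq:direction}
\int_{J^\zeta\cap P}|\zeta\cdot\bn|\,d\Hm^1\le\lambda\mu(\overline P)
\end{equation}
for every open rectangle $P\Subset S$ with a side parallel to $\zeta$. Then the density of $\mu$ with respect to length measure on $J$ is at least $|\zeta\cdot\bn|/\lambda$ almost everywhere on $J^\zeta$.

This suffices. At a given point of $J$, choose $m_\xi=\lfloor N\alpha_\xi\rfloor\sgn(\xi\cdot\bn)$. Then $\zeta$ is horizontal, and $\zeta\cdot\bn/\lambda\to\varphi(\bn)$ as $N\to\infty$. The point belongs to $J^\zeta$ unless $\zeta$ is orthogonal to one fixed nonzero horizontal vector. We can avoid this by changing $m_{e_1}$ or $m_{e_2}$ by one. Since there are only countably many families $(m_\xi)$, the density is at least $\varphi(\bn)$ almost everywhere on $J$.

\emph{Step 2: Counting cuts.} Fix a lattice path from $0$ to $\zeta$ with $|m_\xi|$ steps $\sgn(m_\xi)\xi$ for each $\xi$, and let $L=L_0\sum_\xi|m_\xi|$. If an atom at distance at least $C\eps$ from the top and bottom is cut, the scaled copy of this path starting there contains a broken bond. Each $\xi$-bond lies on at most $\lambda\alpha_\xi$ such copies. Hence the cut points in $P\times(C\eps,h-C\eps)$ have volume at most $\eps h(\lambda\mu(\overline P)+o(1))$.

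Write $P=\{z+t\zeta:z\in\Xi,\ 0<t<\ell\}$, where $\Xi$ is a segment orthogonal to $\zeta$. For a parameter $\pi=(z,x_3,\tau)\in\Xi\times(0,1)^2$, consider those points
\[ x_k=z+(k+\tau)h\zeta+hx_3e_3,\qquad k\in\Z, \]
that lie above $P$. For $\phi\ge0$ we have $\int\sum_k\phi(x_k)\,d\pi=|\zeta|^{-1}h^{-2}\int_{P\times(0,h)}\phi$. Let $N_n(\pi)$ count the cut points $x_0+j\eps\zeta$, $j\in\Z$, in $P\times(C\eps,h-C\eps)$. Since $h/\eps$ is an integer, the volume bound gives
\[ \limsup_n\int N_n\,d\pi\le\lambda\mu(\overline P)/|\zeta|. \]
By Lemma~\ref{lem:three}, $\Phi_n(\pi)=h^{-3}\sum_kf_n^2(x_k)$ is bounded in $L^1$. Moreover, along a subsequence,
\begin{equation}\label{eq:defect}
h^{-1}\sum_{x_k\text{ intact}}(\Delta_n-f_n)_+(x_k)\to0\quad\text{for a.e.\ }\pi.
\end{equation}

As $\eps\ll h^2$, $U[\bar w_n]$ converges locally in measure to $U^{u,v}$. Translations are continuous in measure. Along a further subsequence and for a.e.\ $\pi$, the step function with value $h^{-2}H(\bar w_n(x_k)-x_k)$ on $(kh,(k+1)h)$ therefore converges in measure to $t\mapsto U^{u,v}(z+t\zeta,x_3)$.

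\emph{Step 3: A single line.} Let $\sigma>0$. Fix $\pi$ as above with $N(\pi):=\liminf_n(N_n+\sigma\Phi_n)<\infty$. Along a subsequence, $\Phi_n$ is bounded and the cuts accumulate at no more than $N(\pi)$ values of $t$. Let $I\subset(0,\ell)$ be a nondegenerate compact interval without these values. For large $n$, all $x_k$ with $kh\in I$ are intact. By \eqref{eq:defect} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:holder}
h^{-1}\sum_{kh\in I'}\Delta_n(x_k)\le C|I'|^{1/2}+o(1)
\end{equation}
uniformly over intervals $I'\subset I$.

Put $q_k=(\bar w_n(x_k)-x_k)/h$ and $b_k=(q_{k+1}-q_k)/h$. Then $|b_k-b_{k-1}|\le\Delta_n(x_k)/h$, so \eqref{eq:holder} bounds the oscillation of $b$. The step functions $q$ converge in measure to $(0,0,v)$. It follows that $b$ is bounded on $I$, and a subsequence converges uniformly to a continuous function. This function is the derivative of $(0,0,v)$ along the line. So $v$ and $\nabla v\cdot\zeta$ have continuous representatives on $I$.

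Next, $\big||\zeta+hb_k|-|\zeta|\big|\le\Delta_n(x_k)$ implies $|\zeta\cdot b_k|\le C\Delta_n(x_k)/h+Ch$. The numbers $\zeta\cdot b_k$ are the increments of $\zeta\cdot q_k/h$, which converges in measure to $U^{u,v}\cdot\zeta$. By \eqref{eq:holder}, this limit is continuous on $I$, and hence so is $u\cdot\zeta$.

Apply the slicing theorems to $\nabla v$, $\one_{S_M}$, $\one_{S_M}v$ and $\one_{S_M}u$, for a sequence $M\to\infty$. They show that, on almost every line, each point of $J^\zeta$ is a jump point of the restriction of $v$, $\nabla v\cdot\zeta$ or $u\cdot\zeta$. So the line meets $J^\zeta\cap P$ in at most $N(\pi)$ points. The area formula and Fatou's lemma give
\[ \frac1{|\zeta|}\int_{J^\zeta\cap P}|\zeta\cdot\bn|\,d\Hm^1\le\int N\,d\pi\le\frac{\lambda\mu(\overline P)}{|\zeta|}+C\sigma. \]
Letting $\sigma\to0$ proves \eqref{eq:direction}.
\end{proof}

\subsection{Upper bounds}

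Convergence in measure is metrizable. By a diagonal argument, it is therefore enough to attain the limiting displacement and the energy bound up to arbitrarily small errors.

For smooth $u$ and $v$ we use the ansatz of \cite{FJM06,BS},
\begin{equation}\label{eq:ansatz}
y(Hx)=Hx+\big(h^2(u-(x_3-\tfrac12)\nabla v),\ hv\big)+h^3d(x).
\end{equation}
Here $d(x',0)=0$ and $\partial_3d=b(G)-\frac12|\nabla v|^2e_3$, with $G=G_1+(x_3-\frac12)G_2$ and $b$ as in \eqref{eq:Q2}. A direct computation gives
\[ \nabla y^T\nabla y=\Id+2h^2\sym\bigg(\begin{pmatrix}G&0\\0&0\end{pmatrix}+b(G)\otimes e_3\bigg)+O(h^3). \]
Also $\nabla y=\Id+O(h)$ and $\nabla^2y=O(h)$. So the restriction $w_n$ of $y$ to the lattice has $\bar\nabla w_n=\nabla y\,Z+O(\eps h)$, where $\eps h=o(h^2)$. By polar decomposition and Taylor expansion,
\begin{equation}\label{eq:uniform}
h^{-4}W_{\rm cell}(\bar\nabla w_n)\to\tfrac12Q_2(G)\quad\text{and}\quad U[w_n]\to U^{u,v}
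\end{equation}
uniformly on full cells. Every cell has energy $O(h^4)$. The cells at the top, the bottom and the lateral boundary thus contribute only $O(\eps/h)$ to $\cE_n$.

\begin{proof}[Proof of the remaining assertions of Theorem~\ref{thm:main}]
Restrictions of pairs in $C_c^\infty(\R^2)$ are dense in $\cW$, and $E_{\rm vK}$ is continuous there. For such a pair, $\nabla y=\Id+O(h)$ on the convex slab $\R^2\times[0,h]$, so $E_{\rm nonpen}(w_n)=0$ for large $n$. Now \eqref{eq:uniform} gives the upper bounds in a) and b).

Assume {\bf (B)}, and choose $t$ so that the line $\{x_1=t\}$ meets $S$. The deformations $w_n(x)=x+s_n\one_{\{x_1>t\}}e_3$ keep all atoms at mutual distance at least $\eps$. Only $O(h/\eps^2)$ cells carry energy, so $\cE_n(w_n)\le C\kappa_n$. For $s_n=h$ the limit is $(0,\one_{\{x_1>t\}})\notin\cW$. For $s_n=1$ no subsequence converges, since no rigid motion approximates both parts. This proves b).

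For c), let $(u,v)\in\cA$. By Lusin's theorem, $(u,v,\nabla v)$ agrees outside a small set with a continuous map $(u_0,v_0,q_0)$ on $\overline S$. Take finitely many disjoint closed squares in $S$, of side at most $s$, that fill $S$ up to measure $s$. Over the square with center $\bar x'$ put
\[ w_n(x)=\bar x+(h^2u_0,hv_0)+\exp\big(h(e_3\otimes q_0-q_0\otimes e_3)\big)(x-\bar x),\qquad\bar x=(\bar x',\tfrac h2), \]
with $u_0,v_0,q_0$ evaluated at $\bar x'$. Put $w_n(x)=x+e_3$ for all other atoms. For large $n$, all mutual distances are again at least $\eps$, and $\cE_n(w_n)\le C(s)\kappa_n\to0$. On the cells over the square, $U[w_n]=(u_0-(x_3-\frac12)q_0,v_0)+O(s+h)$. Since $s$ is arbitrary, c) follows.
\end{proof}

\begin{proof}[Proof of the $\limsup$ inequality in Theorem~\ref{thm:critical}]
Let $(u,v)\in\cG$ have finite limiting energy. As in density results for Griffith energies, such as \cite{CC}, we keep a regular part of the crack and remove the places where the rest concentrates.

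\emph{Step 1: Truncation.} By the coarea formula, $\Hm^1((S\cap\partial^*S_M)\setminus J_{\nabla v})\to0$ along a sequence $M\to\infty$. Up to a null set, the jumps of $\one_{S_M}(u,v,\nabla v)$ lie in $J\cup\partial^*S_M$. So we may replace $(u,v)$ by $\one_{S_M}(u,v)$. From now on,
\[ u\in GSBD^2,\qquad v\in GSBV^2,\qquad\nabla v\in SBV^2\cap L^\infty,\qquad J=J_u\cup J_v\cup J_{\nabla v}. \]

\emph{Step 2: Smoothing.} Let $\sigma>0$. By rectifiability there is a finite union $\Sigma\subset S$ of disjoint compact $C^1$ arcs with $\Hm^1(J\triangle\Sigma)\le\sigma$. We can take each arc to be a graph of slope at most $\frac1{10}$ in suitable coordinates. Remove from $S\setminus\Sigma$ closed discs about the endpoints, of total radius at most $\sigma$, and call the rest $S_0$. We call a function on $S_0$ \emph{piecewise smooth} if it extends smoothly near each point of $\overline{S_0}$, separately from the two sides at points of $\Sigma$.

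There is a piecewise smooth vector field $\bt$ with $|\bt|\le C(S)$ such that
\[ \hat B(x):=B_{2s}(x+s\bt(x))\subset S\setminus\Sigma\quad\text{for all }x\in S_0\text{ and all small }s. \]
Near an arc, take $\pm4$ times the vertical unit vector of the graph. Near $\partial S$, glue large multiples of the inward directions of the Lipschitz charts by a partition of unity.

Let $(\psi_j)_{j\in\Z^2}$ be a smooth partition of unity on the scale $s$, subordinate to the discs $B_j=B_s(sj)$. For $B_j\subset S$ put
\[ \|f\|_j=\inf\big\{t\ge0:|B_j\cap\{|f|>t\}|\le\tfrac14|B_j|\big\}. \]
For $f\in\{u,v\}$, let $p_j$ minimize $\|f-p\|_j$ up to an error $s^3$ among polynomials $p$ of degree at most two. Define the piecewise smooth function
\[ f_s(x)=\sum_j\psi_j(x+s\bt(x))\,p_j(x),\qquad x\in S_0. \]
Only discs $B_j\subset\hat B(x)$ contribute at $x$. For any polynomial $p$ of degree at most two, $|p_j-p|\le2\|f-p\|_j+s^3$ on half of $B_j$. By equivalence of norms, for small $s$,
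\begin{equation}\label{eq:poly}
|\nabla^k(f_s-p)(x)|\le Cs^{-k}\Big(\max_{B_j\subset\hat B(x)}\|f-p\|_j+s^3\Big),\qquad k=0,1,2.
\end{equation}

Let $\theta$ belong to $\tau=\frac1{16}$ in Lemma~\ref{lem:linear}, and discard the points $x$ with $\Hm^1(J\cap\hat B(x))>\theta s$. Since $\Hm^1(J\setminus\Sigma)\le\sigma$, they can be covered by at most $C\sigma/s$ discs of radius $Cs$, where $C=C(S)$. At any other point, apply Lemma~\ref{lem:linear} on $\hat B(x)$ after subtracting a polynomial, and use \eqref{eq:poly}. For $(\mathcal D,f)$ equal to $(e,u)$, $(\nabla,v)$ or $(\nabla^2,v)$, this gives
\[ |\mathcal Df_s(x)-T|\le Cs^{-2}\int_{\hat B(x)}|\mathcal Df-T|+Cs \]
for every constant vector or symmetric matrix $T$.

With $T=0$ we see that $\nabla v_s$ is uniformly bounded at these points, and that $e(u_s)$ and $\nabla^2v_s$ are dominated there by $C(1+\cM|e(u)|+\cM|\nabla^2v|)\in L^2$. Almost every $x$ is a Lebesgue point at which $J$ has length density zero. With $T=\mathcal Df(x)$ we get $\mathcal Df_s\to\mathcal Df$ a.e.\ on $S_0$. Taking $p$ constant in \eqref{eq:poly} gives $f_s\to f$ a.e.\ on $S_0$. By dominated convergence, the von-K\'arm\'an energy of $(u_s,v_s)$ outside the discs is at most $E_{\rm vK}(u,v)+\sigma$ for small $s$. Fix such an $s$, so small that $U^{u_s,v_s}$ is within $\sigma$ of $U^{u,v}$ in measure over $S_0$.

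\emph{Step 3: Opening the crack.} The functions $u_s,v_s$ continue smoothly across $\Sigma$ from either side. With arbitrarily small errors, we may thus replace the arcs by inscribed polygons. Next add to $v_s$ a small multiple of a piecewise smooth function that has jump one across $\Sigma\cap\overline{S_0}$. For almost every choice of the multiple, the jump of $v_s$ vanishes only on a compact $\Hm^1$-null set. Cover this set and the closures of all previous discs by a finite union $O$ of open discs of total radius at most $C\sigma$. The modulus of the jump of $v_s$ is then bounded below by a positive constant on $\Sigma\setminus O$.

\emph{Step 4: The recovery sequence.} Over $\overline S\setminus O$, define $w_n$ by \eqref{eq:ansatz} with $(u_s,v_s)$, assigning the atoms over $\Sigma$ to one fixed side. Over $O$, put $w_n(x)=x+e_3$. For large $n$, the corners of a cell fall into at most three groups: those over $O$ and those on either side of $\Sigma$. Cells with a single group have zero energy or are covered by the estimates for \eqref{eq:ansatz}.

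There are $O(h/\eps^2)$ other cells. In these, a bond within a group has energy $O(h^4)$. A bond between two groups has length at least $ch\gg\eps$, so its energy is $\alpha_\xi+o(1)$, and $\chi$ vanishes on the cell. Such a bond crosses the polygons $\Sigma$ or the circles bounding $O$. The number of these bonds in direction $\xi$ is at most
\[ \frac h{\eps^2}\Big(\int_\Sigma|\xi\cdot\bn|\,d\Hm^1+C\sigma+o(1)\Big). \]
Altogether,
\[ \limsup_{n\to\infty}\cE_n(w_n)\le E_{\rm vK}(u,v)+\kappa\int_J\varphi(\bn)\,d\Hm^1+C\sigma. \]
Finally, $U[w_n]\to U^{u_s,v_s}$ in measure over $S\setminus O$, and $|O|\le C\sigma^2$. Letting $\sigma\to0$ completes the proof.
\end{proof}

\end{document}
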